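\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\def\FF{\mathbb F}\def\ZZ{\mathbb Z}\def\QQ{\mathbb Q}\def\RR{\mathbb R}\def\PP{\mathbb P}
\def\cO{\mathcal O}\def\OK{\mathcal O_K}\def\cS{\mathcal S}\def\cF{\mathcal F}\def\cT{\mathcal T}
\def\cG{\mathcal G}\def\cI{\mathcal I}\def\cR{\mathcal R}\def\fm{\mathfrak m}\def\fp{\mathfrak p}
\def\GL{\mathrm{GL}}\def\SL{\mathrm{SL}}\def\LT{\mathrm{LT}}
\def\Hom{\operatorname{Hom}}\def\Gal{\operatorname{Gal}}\def\gr{\operatorname{gr}}
\def\Spec{\operatorname{Spec}}\def\Spa{\operatorname{Spa}}\def\Spf{\operatorname{Spf}}
\def\soc{\operatorname{soc}}\def\Ind{\operatorname{Ind}}
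\def\rhobar{\overline\rho}\def\rbar{\overline r}\def\Kbar{\overline K}
\newcommand{\smat}[1]{\left(\begin{smallmatrix}#1\end{smallmatrix}\right)}
\newcommand{\ps}[1]{[\![#1]\!]}
\newcommand{\ang}[1]{\langle#1\rangle}

\title{A local characterization of the mod $p$ Langlands correspondence for $\GL_2(\QQ_{p^2})$: the irreducible case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $p\ge5$, let $K=\QQ_{p^2}$ and let $\rhobar$ be a generic irreducible two-dimensional mod $p$ representation of $\Gal(\Kbar/K)$. Breuil and Pa\v sk\=unas constructed infinitely many irreducible admissible representations of $\GL_2(K)$ with the central character and the $\GL_2(\OK)$-socle prescribed by $\rhobar$. We prove that at most one representation with these properties has Gelfand--Kirillov dimension at most $2$. This characterizes in purely local terms the representation found in the mod $p$ cohomology of Shimura curves. In particular, under the usual global hypotheses, that representation depends only on $\rhobar$.
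\end{abstract}

\tableofcontents

\section{Introduction}

Fix a prime $p\ge5$ and a finite unramified extension $K$ of $\QQ_p$. When $K=\QQ_p$, the supersingular representation of $\GL_2(K)$ attached to an irreducible mod $p$ Galois representation $\rhobar$ can be recognized from its central character and its Serre weights (\cite{Bre03}).

For larger $K$ these data are far from sufficient. Infinitely many irreducible admissible representations share them (\cite{BP12}). Already for $K=\QQ_{p^2}$, such a representation is not determined by the diagram from which it is built (\cite{Hu10}), and it is never finitely presented (\cite{Schr15}). The basic problem left open by \cite{BP12} is to say which of them corresponds to $\rhobar$. The candidates studied so far are of global origin.

We recall these candidates. From now on $K=\QQ_{p^2}$ and $\FF$ is a sufficiently large finite field of characteristic $p$. We fix an absolutely irreducible $\rhobar:\Gal(\Kbar/K)\to\GL_2(\FF)$ such that, up to twist,
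\begin{equation}\label{generic}
\rhobar|_{I_K}\cong\omega_4^{h}\oplus\omega_4^{p^2h},\quad h=(r_0+1)+p(r_1+1),\quad 2\le r_0\le p-3,\quad 1\le r_1\le p-4,
\end{equation}
where $\omega_4$ is a fundamental character of level $4$. Its set of Serre weights $W(\rhobar)$ has four elements. Let $F$ be a totally real field unramified at $p$, with a place $v$ such that $F_v=K$. Let $\rbar$ be a modular representation of $\Gal(\overline F/F)$ with $\rbar_v^\vee\cong\rhobar$, and let $\pi(\rbar)\neq0$ be the local factor at $v$ of the $\rbar$-part of the mod $p$ cohomology of a tower of Shimura curves over $F$. Assume the global hypotheses (i)--(iv) of \cite[\S1]{Wan24}, and that $13\le r_0\le p-14$ and $12\le r_1\le p-15$. By \cite{BHHMS1,BHHMS2} (see also \cite[\S1.1]{BHHMS4}), the representation $\pi=\pi(\rbar)$ has the following properties, where $\omega$ is the mod $p$ cyclotomic character.
\begin{enumerate}
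\item[(a)] $\pi$ is irreducible and admissible, with central character $\det(\rhobar)\omega^{-1}$.
\item[(b)] $\soc_{\GL_2(\OK)}\pi\cong\bigoplus_{\sigma\in W(\rhobar)}\sigma$.
\item[(c)] $\pi$ has Gelfand--Kirillov dimension at most $2$.
\end{enumerate}

Several invariants of $\pi(\rbar)$ are known to depend only on $\rhobar$. Dotto and Le proved this for the diagram (\cite{DL21}). The multivariable $(\varphi,\OK^\times)$-module $D_A(\pi(\rbar))$ was computed in \cite{BHHMS3}, and Wang did the same for non-semisimple parameters (\cite{Wan24,Wan25}). Whether $\pi(\rbar)$ itself depends only on $\rhobar$ is the locality question of \cite[\S1]{BHH26}, where it is noted that no example with $K\ne\QQ_p$ is known. We show that (a)--(c) already determine the representation.

\begin{theorem}[\S\ref{Sec main}]\label{main}
Let $\rhobar$ be as in \eqref{generic}. Up to isomorphism, at most one smooth representation of $\GL_2(\QQ_{p^2})$ over $\FF$ satisfies \textup{(a)}, \textup{(b)} and \textup{(c)}.
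\end{theorem}

The statement and the proof are local. Nothing is assumed about the diagram of $\pi$, and $\pi$ need not occur in any cohomology group. The proof also describes the restriction of $\pi$ to $\smat{p^\ZZ&K\\0&1}$ explicitly (Theorem \ref{model}).

\begin{corollary}\label{local}
Under the global hypotheses above, $\pi(\rbar)$ depends only on $\rhobar$.
\end{corollary}

In the same way, any other construction, global or local, yields this representation as soon as it satisfies (a)--(c).

\begin{corollary}\label{others}
With at most one exception, the representations satisfying \textup{(a)} and \textup{(b)} have Gelfand--Kirillov dimension at least $3$. Those of dimension at least $3$ do not lie in the category $\mathcal C$ of \cite{BHHMS2}. Nor do they occur in the reduction of an admissible unitary Banach representation whose locally analytic vectors have an infinitesimal character.
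\end{corollary}

The proof has three steps. First, (c) forces the Galois group to act through a finite quotient on the image of $\pi$ under Scholze's functor (\cite{Sch18}). As a result, $\pi$ maps to the cohomology of the Lubin--Tate tower by Kummer classes of \emph{bounded} functions. Second, such classes can be restricted to the ordinary boundary of the tower. This embeds $\pi$ in a space $\cT$ on which the unipotent group acts through power series in two Lubin--Tate variables. Third, we solve in $\cT$ the relations imposed by (b), by an analysis of leading terms.

The space $\cT$ is a two-variable analogue of Colmez's model $\widetilde D/\widetilde D^+$ for $\GL_2(\QQ_p)$ (\cite{Col10}). It is close to the $(p,p^{-1})$-coinvariants that \cite{BHH26} uses to construct a conjectural model for the restriction of $\pi(\rbar)$ to the mirabolic subgroup. Our description of the boundary is a local form of results of Caraiani and Scholze (\cite{CS17}); see also \cite{How20,GvHH26}.

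We do not treat reducible $\rhobar$ or fields of larger degree. The degree matters because the Cartier dual of the Lubin--Tate group has dimension $[K:\QQ_p]-1$. We also give no local proof that a representation satisfying (a)--(c) exists.

\subsection*{Organization of the article}
In \S\ref{Sec dim} we prove a finiteness result for Iwasawa modules. In \S\ref{Sec weights} we list the relations that follow from (b). In \S\ref{Sec LT} we construct the classes on the Lubin--Tate tower, and in \S\ref{Sec boundary} we restrict them to the boundary. The computation in $\cT$ occupies \S\ref{Sec comp}, and \S\ref{Sec main} concludes.

\subsection*{Notation}
Let $q=p^2$ and fix an embedding $\FF_q\subseteq\FF$. Let $C$ be the completion of $\Kbar$. Put $G=\GL_2(K)$ and $J=D^\times$, where $D$ is the quaternion division algebra over $K$. We write $B$, $N$, $I$ and $I_1$ for the upper triangular Borel subgroup, its unipotent radical, the Iwahori subgroup and the pro-$p$ Iwahori subgroup. We set
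\[
n_b=\smat{1&b\\0&1},\quad N_0=\{n_b:b\in\OK\},\quad t=\smat{p&0\\0&1},\quad\Pi=\smat{0&1\\p&0},\quad Q=N\rtimes t^\ZZ.
\]
Let $T_q$ be the group of diagonal matrices with Teichm\"uller entries, and $T_q^1=T_q\cap\SL_2(K)$.

For $j\in\ZZ/2$ let $Y_j=\sum_{a\in\FF_q^\times}a^{-p^j}n_{[a]}$, so that $\FF\ps{N_0}=\FF\ps{Y_0,Y_1}$. The coordinates of a vector $m=(m_0,m_1)$ are indexed by $\ZZ/2$. We write $|m|=m_0+m_1$, $\varphi m=(pm_1,pm_0)$ and $Y^m=Y_0^{m_0}Y_1^{m_1}$, so that $tY^m=Y^{\varphi m}t$. Inequalities between vectors are meant coordinatewise.

The dimension of a finitely generated module over the Iwasawa algebra of a uniform group is the Krull dimension of its associated graded module. The Gelfand--Kirillov dimension $d(\pi)$ of an admissible representation is the dimension of its dual.

\section{Iwasawa modules of dimension at most 2}\label{Sec dim}

In this section, $\Gamma$ is a uniform open subgroup of $\SL_2(K)$ or $\SL_1(D)$, and $\Lambda=\FF_p\ps\Gamma$ has maximal ideal $\fm$. All modules are finitely generated. The main result is Proposition \ref{hom}.

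Under a Casimir annihilation condition, the next lemma follows from \cite{ZH26}. Our use of Frobenius is in the spirit of \cite{AWZ08}.

\begin{lemma}\label{gap}
No $\Lambda$-module has dimension $1$.
\end{lemma}
\begin{proof}
Suppose that $X$ has dimension $1$. Choose $g\in\Gamma\setminus\Gamma^p$ such that the symbol $\bar z$ of $z=g-1$ is not nilpotent on $\gr X$. Let $X_z$ be the microlocalization of $X$ at $\bar z$ (\cite[Ch.~IV]{LvO96}). It is a complete filtered $\Lambda$-module on which $z$ is invertible, and $\gr X_z=(\gr X)[1/\bar z]$. The graded pieces of $\gr X$ have bounded dimension, so $X_z$ is a nonzero finite-dimensional $\FF_p(\!(z)\!)$-vector space.

The centralizer $Z\cong\ZZ_p^2$ of $g$ in $\Gamma$ acts linearly on this space. Since $\FF_p\ps Z$ is not algebraic over $\FF_p\ps z$, some nonzero $f\in\FF_p\ps Z$ kills $X_z$. Replace $X$ by its image in $X_z$. Then $fX=0$, and $X$ is still infinite because $z$ acts injectively.

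Let $\mathfrak g=\log\Gamma$, an additive group, and view $f$ in $\FF_p\ps{\log Z}\subseteq\FF_p\ps{\mathfrak g}$. Let $\mathfrak a$ be the ideal generated by the conjugates of $f$ under the adjoint action. The adjoint representation has no trivial subquotient. So Chai's rigidity theorem (\cite[Thm.~4.3]{Cha08}) applies: every reduced irreducible closed formal subscheme of $\Spf\overline\FF_p\ps{\mathfrak g}$ that is stable under an open subgroup of $\Gamma$ is a formal subtorus. As $\mathfrak g[1/p]$ is a simple Lie algebra over $\QQ_p$ and $\mathfrak a\ne0$, the ideal $\mathfrak a$ is open. It therefore contains $[a]-1$ for all $a\in p^k\mathfrak g$, for some $k$.

Put $\Gamma_n=\Gamma^{p^n}$. The map $a\mapsto\exp(p^na)$ induces a $\Gamma$-equivariant ring homomorphism $\FF_p\ps{\mathfrak g}\to\FF_p[\Gamma_n/\Gamma_{2n}]$, which sends $f$ to $f^{p^n}$. Hence the image of $\mathfrak a$ kills the coinvariants $X_{\Gamma_{2n}}$, and $\Gamma_{n+k}$ acts trivially on them. Take $n=k+1$, and let $\mathfrak b$ be the augmentation ideal of $\Gamma_{2n-1}$. We obtain $\mathfrak bX\subseteq\mathfrak b^2X$, so $\mathfrak bX=0$. Thus $X$ is finite, a contradiction.
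\end{proof}

\begin{proposition}\label{hom}
If $X$ and $X'$ have dimension at most $2$, then $\Hom_\Lambda(X,X')$ is finite.
\end{proposition}
\begin{proof}
Call a module \emph{critical} if it has dimension $2$ and all its proper quotients are finite. A nonzero module of dimension at most $2$ has a nonzero submodule that is finite or critical. Indeed, if there is no nonzero finite submodule, a nonzero submodule of minimal multiplicity is critical by Lemma \ref{gap}. By d\'evissage we may therefore assume that $X$ and $X'$ are critical. A nonzero map between them is then injective with finite cokernel.

If $\psi$ is a nonzero endomorphism of $X$ with image in $\fm X$, then $\dim X/\fm^nX\le\dim X/\psi^nX=O(n)$, which is absurd. Now fix a nonzero $\phi:X\to X'$. If $\phi'$ has image in $\fm\phi(X)$, then taking $\psi=\phi^{-1}\phi'$ shows that $\phi'=0$. So $\Hom_\Lambda(X,X')$ embeds in the finite group $\Hom_\Lambda(X,X'/\fm\phi(X))$.
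\end{proof}

\section{Weight cycling}\label{Sec weights}

In this section we record the standard consequences of (b). Until the end of \S\ref{Sec comp}, $\pi$ is an irreducible admissible representation of $G$ that satisfies (b) and (c) and on which the central element $p$ acts trivially.

Define a sequence $(a_i)_{i\in\ZZ}$ of period $4$ by
\[
(a_0,a_1,a_2,a_3)=(p-2-r_1,\ p-1-r_0,\ r_1+1,\ r_0).
\]
Then $2\le a_i\le p-3$ and $a_{i+2}=p-1-a_i$. Define $s^{(i)},m^{(i)}\in\ZZ^2$ by
\[
s^{(i)}_i=a_{i-1},\quad s^{(i)}_{i+1}=p-2-a_i,\qquad m^{(i)}_i=p-1,\quad m^{(i)}_{i+1}=a_i.
\]
By \cite[\S16]{BP12} we have $W(\rhobar)=\{\sigma_i:i\in\ZZ/4\}$, where $\sigma_i$ is a twist of the Serre weight with parameter $s^{(i)}$. In particular $s^{(0)}=r:=(r_0,r_1)$. Moreover, $\sigma_{i+1}$ is a constituent of the principal series of $\GL_2(\FF_q)$ with socle $\sigma_i$.

\begin{lemma}\label{cycle}
There are $\lambda\in\FF^\times$ and nonzero vectors $v_i\in\sigma_i^{I_1}\subseteq\pi$, for $i\in\ZZ$, with $v_{i+4}=\lambda v_i$ and with the following properties. Write $s=s^{(i)}$.
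\begin{enumerate}
\item We have $v_{i+1}=Y^{m^{(i)}}tv_i$ and $Y_{i+1}^{a_i+2}tv_i=0$.
\item We have $\Pi v_i=\epsilon_iY^{(p-1,p-1)-s}tv_i$ and $v_i=\epsilon_i'Y^st\Pi v_i$, where $\epsilon_i,\epsilon_i'\in\FF^\times$ depend only on $\sigma_i$. Also $\sigma_i=\FF[N_0]t\Pi v_i$.
\item The operator $U=\sum_{a\in\FF_q}n_{[a]}t$ satisfies $U^2=0$ on $\pi^{I_1}$.
\item The restriction $\pi|_B$ is irreducible, and $\pi^N=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The socle is multiplicity free, so $\pi$ is absolutely irreducible. The socle has length $4$, so $\pi$ is supersingular by \cite{BL94}. Now (iv) follows from \cite{Pas07}. The spherical Hecke operator acts by zero on the line $\Hom_{\GL_2(\OK)}(\sigma_i,\pi)$, which means that $Uv_i=0$.

For a $T_q$-eigenvector $v\in\pi^{I_1}$, the vector $Uv$ is zero or generates a Serre weight (\cite[\S2]{BP12}). So $Uv$ is a multiple of some $v_i$, and this gives (iii).

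The $\GL_2(\OK)$-span $V$ of $\Pi v_i$ is a quotient of the principal series with socle $\sigma_i$. That socle maps to zero because $Uv_i=0$. The middle layer of the principal series is $\sigma_{i+1}\oplus\sigma'$, where $\sigma'$ has coordinates $p-2-s_i$ and $s_{i+1}-1$ in positions $i$ and $i+1$. The cosocle has parameter $(p-1,p-1)-s$. Neither $\sigma'$ nor the cosocle lies in $W(\rhobar)$. So $V$ has socle $\sigma_{i+1}$, and $\sigma'$ is not a constituent of $V$.

Up to nonzero constants, the vectors $Y^mtv_i$ are the images of the standard eigenvectors of \cite[Lemma~2.7]{BP12}. By that lemma, $Y^{m^{(i)}}tv_i$ spans $\sigma_{i+1}^{I_1}$, and the character of $Y_{i+1}^{a_i+2}tv_i$ occurs only in $\sigma'$. The lemma also gives the first relation in (ii), since it holds modulo the socle of the principal series. The rest of (ii) takes place inside $\sigma_i$, because $t\Pi$ acts as $\smat{0&1\\1&0}$. Finally we normalize the $v_i$ so that (i) holds exactly.
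\end{proof}

The group $T_q^1\cong\FF_q^\times$ acts on $v_0$ by $a\mapsto a^{r_0+pr_1}$ and on $\Pi v_0$ by the inverse character. Comparing digits gives
\begin{equation}\label{character}
r_0+pr_1\not\equiv0,\ \pm2,\ \pm2p\pmod{q-1}.
\end{equation}

\section{Classes on the Lubin--Tate tower}\label{Sec LT}

In this section we map $\pi$ to the cohomology of the \emph{schemes} underlying the Lubin--Tate tower. The main result is Proposition \ref{classes}.

We form the Lubin--Tate tower of the formal $\OK$-module of height $2$ over $\FF_q$ with $[p](X)=X^{q^2}$. The tower and the action of $G$ are defined over $\OK$. The action of $J$ is defined over the unramified quadratic extension $K_2$ of $K$. For an open subgroup $V\subseteq\GL_2(\OK)$, let $M_V$ be the space of level $V$ over $C$, and let $M_\infty$ be the perfectoid limit.

The quotient $M_V/p^\ZZ$ comes from a normal formal scheme $\Spf A_V$ over $\OK$, finite over two copies of $\Spf\OK\ps u$. The group $G$ acts on $A=\varinjlim A_V$. We use the following facts.
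\begin{enumerate}
\item[(L1)] The period maps identify $M_\infty/G$ with $\PP^1_C$, and $M_\infty/J$ with the Drinfeld half plane $\Omega$. Both maps are torsors. Up to twists by characters, the pullbacks of $\cO_{\PP^1}(1)$ and $\cO_\Omega(-1)$ are both the Lie algebra of the universal group (\cite{SW13}).
\item[(L2)] The set $\pi_0(M_\infty)$ is a $K^\times$-torsor, on which $G$ and $J$ act through the determinant and the reduced norm (\cite{Str08}).
\item[(L3)] The ring $A_I$ is a product of two copies of $\OK\ps{a,b}/(ab-p)$ (\cite{Car86}). On one branch of the special fibre the subgroup of order $q$ is connected, and on the other it is generically \'etale. The element $\Pi$ exchanges the two kinds of branches. The tame cover $M_{I_1}$ of $M_I$ is therefore a disjoint union of open annuli.
\end{enumerate}

An admissible representation $\pi'$ of $G$ defines a sheaf $\cF_{\pi'}$ on the stack $\mathcal P=[\PP^1_C/J]=[\Omega/G]$. Put $\cS(\pi')=R\Gamma(\PP^1_C,\cF_{\pi'})$, with cohomology groups $\cS^i(\pi')$. Let $\mathbb D$ denote derived smooth duality. By \cite{Koh17}, the representations $\mathbb D^i(\pi')$ are admissible, they vanish for $i>d(\pi')$, and $\mathbb D^{d(\pi')}(\pi')$ has Gelfand--Kirillov dimension $d(\pi')$. We fix a primitive $p$-th root of unity and omit Tate twists.

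\begin{theorem}\label{known}
Let $\pi'$ be an admissible representation of $G$.
\begin{enumerate}
\item \textup{(\cite[Thm.~1.1]{Sch18})} The $J$-representations $\cS^i(\pi')$ are admissible and vanish for $i>2$. They do not change when $C$ is enlarged, and they carry a continuous Galois action commuting with $J$.
\item \textup{(The duality theorem of \cite{HM22})} We have $\mathbb D(\cS(\pi'))\cong\cS(\mathbb D(\pi'))[2]$.
\end{enumerate}
\end{theorem}

Let $f:\mathcal P\to[\Spa C/J]$ be the structure map. We take direct images in the $v$-topology. For \'etale sheaves on locally spatial diamonds, $v$-cohomology agrees with \'etale cohomology (\cite[\S14]{Sch17}). Let $c_1\in H^2(\mathcal P,\FF_p)$ be the Chern class of the tangent bundle of $\PP^1$.

\begin{lemma}\label{diagonal}
Let $\cF=\cF_{\pi'}$. The pullback of $Rf_*\cF$ to $\Spa C$ is the constant complex $\cS(\pi')$. There is a canonical map $\kappa:\cF\to f^*Rf_*\cF[2]$ with the following properties.
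\begin{enumerate}
\item The composite of $\kappa$ with the counit $f^*Rf_*\cF[2]\to\cF[2]$ is the cup product with $c_1$.
\item The composite $\cS(\pi')\xrightarrow{\kappa}R\Gamma(\PP^1_C,\FF_p)\otimes\cS(\pi')[2]\xrightarrow{\mathrm{tr}}\cS(\pi')$ is the identity.
\end{enumerate}
\end{lemma}
\begin{proof}
Over a strictly totally disconnected base, the stalks of $Rf_*\cF$ are the cohomology of $\cF$ on fibres $\PP^1\times\Spa(C',C'^+)$. Since $\cF$ is overconvergent, we may replace $C'^+$ by $\cO_{C'}$. The first assertion then follows from Theorem \ref{known}(i).

Let $\Delta$ be the diagonal of $[\PP^1_C\times\PP^1_C/J]$. The line bundle $\cO(\Delta)$ is trivialized away from $\Delta$, so Kummer theory gives a cycle class $\Delta_*\FF_p\to\FF_p[2]$. We tensor it with $\mathrm{pr}_2^*\cF$ and apply $R\mathrm{pr}_{1*}$ to obtain $\kappa$. Part (i) holds because $\cO(\Delta)|_\Delta$ is the tangent bundle. Part (ii) holds because $R\mathrm{pr}_{2*}\mathrm{pr}_2^*\cF=\cF\otimes R\Gamma(\PP^1_C,\FF_p)$ on $\PP^1_C$, and $\Delta$ has degree one on the fibres of $\mathrm{pr}_2$.
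\end{proof}

\begin{lemma}\label{finite}
We have $\cS^0(\pi)=\cS^2(\pi)=0$. An open subgroup of $\Gal(\Kbar/K_2)$ acts trivially on $\cS^1(\pi)$.
\end{lemma}
\begin{proof}
By (L2) we have $\cS^0(\pi)\cong\pi^{\SL_2(K)}=0$. Let $\pi'$ be admissible with a central character. By Lemma \ref{diagonal}(ii), the map $\ell\mapsto\ell\circ\kappa$ embeds $\cS^2(\pi')^\vee$ in $\Hom_{\PP^1_C}(\cF_{\pi'},\FF)$. By (L2), the latter is dual to the $\SL_2(K)$-coinvariants of $\pi'$. So $\cS^2(\pi')$ is finite-dimensional, and $\cS^2(\pi)=0$.

The complex $\mathbb D(\pi)$ lies in degrees at most $2$, by (c). Theorem \ref{known}(ii) now gives $\mathbb D^i(\cS^1(\pi))=0$ for $i>3$. It also shows that $\mathbb D^3(\cS^1(\pi))=\cS^2(\mathbb D^2(\pi))$ is finite-dimensional. Hence $d(\cS^1(\pi))\le2$.

Since $\cS^1(\pi)$ has a central character, Proposition \ref{hom} shows that $\operatorname{End}_J(\cS^1(\pi))$ is finite. The Galois action thus has finite image, and its kernel is open by continuity.
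\end{proof}

A vector $v\in\pi^V$ is a section of $\cF_\pi$ over $[M_V/J]=[\Omega/V]$. It gives a class $\kappa(v)\in H^1([M_V/J],\cS^1(\pi))$. For $\ell\in\cS^1(\pi)^\vee$, we pull this class back to $M_V$ and apply $\ell$, and we obtain $\kappa_\ell(v)\in H^1(M_V,\FF)$. The map $\kappa_\ell$ is compatible with change of level and with the action of $G$.

\begin{lemma}\label{nonzero}
There is an $\ell$ such that $\kappa_\ell(v_0)\ne0$ in $H^1(M_{I_1},\FF)$.
\end{lemma}
\begin{proof}
Suppose not. On an affinoid $W\subseteq M_{I_1}$, the class $\kappa(v_0)$ lies in $H^1(W,\FF)\otimes\cS^1(\pi)$, so it vanishes there. Trivializations can be chosen compatibly along an increasing union of connected affinoids. Hence $\kappa(v_0)$ vanishes on $M_{I_1}$, and it comes from $H^1(J,H^0(M_{I_1},\cS^1(\pi)))$. The group $T_q^1$ acts trivially on this space by (L2), so $\kappa(v_0)=0$ by \eqref{character}. Lemma \ref{diagonal}(i) gives $c_1\cup v_0=0$ on $[\Omega/I_1]$.

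Every continuous character $J\to C^\times$ has a continuous $p$-th root, and $p$ is odd. So (L1) allows us to replace $c_1$ by the Chern class of $\cO_\Omega(1)$, twisted by a character of $I_1$.

Let $\Omega_n\subset\Omega$ be the standard affinoid obtained by removing open discs indexed by $P_n=\PP^1(\OK/p^n)$. Pull back to $[\Omega_n/I_1]$, now regarding $I_1$ as a discrete group. The line bundle is trivial on $\Omega_n$, and the action of $I_1$ on it is given by the factor of automorphy $cz+d$, up to constants. The Cartan--Leray spectral sequence shows that the Kummer class of this cocycle, tensored with $v_0$, vanishes in $H^1(I_1,H^1(\Omega_n,\FF)\otimes\pi)$.

Apply the residue map from $H^1(\Omega_n,\FF)$ to the space $\FF[P_n]^0$ of divisors of degree zero. We find that $g\mapsto(g[\infty]-[\infty])\otimes v_0$ is a coboundary in $\FF[P_n]^0\otimes\pi$. Equivalently, some $I_1$-equivariant map from the functions on $P_n$ to $\pi$ sends $1$ to $v_0$. For each $n$ these maps form a finite set. Passing to the limit, we obtain an $I_1$-equivariant map $C^\infty(\PP^1(K),\FF)\to\pi$ that sends $1$ to $v_0$.

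Put $\mathcal H=\Hom_{I_1}(C^\infty(\OK,\FF),\pi)$. Since $\PP^1(K)=\OK\sqcup\Pi\OK$, we have $v_0=\phi(1)+\Pi\phi'(1)$ for some $\phi,\phi'\in\mathcal H$. The set $\mathcal H$ is finite by Proposition \ref{hom}.

For $\psi\in\mathcal H$, let $\Theta\psi$ be the $N_0$-equivariant map that equals $t\psi t^{-1}$ on functions supported in $p\OK$. The stabilizer of $p\OK$ in $I_1$ is contained in $tI_1t^{-1}$, so $\Theta\psi\in\mathcal H$. The operator $\Theta$ is injective, hence bijective, and $(\Theta\psi)(1)=U\psi(1)$. By Lemma \ref{cycle}(iii), $\psi(1)=0$ for every $\psi\in\mathcal H$. Thus $v_0=0$, a contradiction.
\end{proof}

\begin{proposition}\label{classes}
There is a $G$-equivariant map $\mathrm{cl}:\pi\to H^1(\Spec(A\otimes_{\OK}\Kbar),\FF)$ such that $\mathrm{cl}(v_0)$ comes from a class in $H^1(\Spec(A_{I_1}\otimes\Kbar),\FF)$ with the following properties. It has the same $T_q$-character as $v_0$, and it is nonzero on $M_{I_1}$.
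\end{proposition}
\begin{proof}
The maps $H^1(\Spec(A_V\otimes\Kbar),\FF)\to H^1(M_V,\FF)$ are injective. Indeed, an analytic section of an algebraic finite \'etale cover is defined over a finite extension of $K$. It is given by functions integral over $A_V[1/p]$. These are bounded, hence algebraic by \cite[Thm.~7.4.1]{dJ95}.

Take $\ell$ as in Lemma \ref{nonzero}. The class $\kappa_\ell(v_0)$ is invariant under $p^\ZZ$. By Lemma \ref{finite} it is also fixed by $\Gal(\Kbar/K')$ for some finite extension $K'$ of $K_2(\mu_p)$. Enlarge $K'$ so that each component of $M_{I_1}$ is an open annulus over $K'$ with a rational point.

On each closed subannulus containing that point, the Hochschild--Serre spectral sequence shows that the class descends uniquely to a class over $K'$ that is trivial at the point. The resulting torsors glue. An open annulus over $K'$ has trivial Picard group (\cite{Laz62}), and its units are bounded. So $\kappa_\ell(v_0)$ is a linear combination of Kummer classes of units of $A_{I_1}\otimes K'$.

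Since $v_0$ generates $\pi$, the whole image of $\kappa_\ell$ consists of algebraic classes. We take $\mathrm{cl}=\kappa_\ell$.
\end{proof}

\section{The ordinary boundary}\label{Sec boundary}

In this section we embed $\pi|_Q$ in a representation defined by power series. The main result is Proposition \ref{embedding}.

Let $\LT$ be the Lubin--Tate group of $K$ for the uniformizer $p$. Its special fibre $\mathbb H$ has dimension $1$ and height $2$ as a $p$-divisible group, and $[p]$ is the $q$-Frobenius. The same holds for the Cartier dual $\mathbb H^\vee$. We write their universal covers as $\Spf\FF_q\ps{x^{1/p^\infty}}$ and $\Spf\FF_q\ps{y^{1/p^\infty}}$. We choose the coordinates so that the Tate modules are the subgroup schemes $V(x)$ and $V(y^p)$, so that $[a]x=ax$ for $a\in\FF_q^\times$, and so that $[a]$ acts linearly on $y$.

The Weil pairing of the universal covers is a series $\mathbf e(x,y)\in\FF_q\ps{x^{1/p^\infty},y^{1/p^\infty}}$. It satisfies $\mathbf e(x^q,y)=\mathbf e(x,y^q)=\mathbf e(x,y)^p$. Put
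\[
P_j=\sum_{a\in\FF_q^\times}a^{-p^j}\mathbf e(ax,y),\qquad e_k=(p^k,p^{-k})\quad(k\in\ZZ),\qquad X^{(a,b)}=x^ay^b.
\]
Then $P_j(x^q,y)=P_j(x,y^q)=P_{j-1}(x,y)^p$.

\begin{lemma}\label{series}
Every monomial $x^ay^b$ of $P_j$ satisfies $a\equiv b\equiv p^j$ modulo $(q-1)\ZZ[1/p]$. There is $c_j\in\FF_q^\times$ such that
\[
P_j=c_j\sum_{k\equiv j\ (2)}X^{e_k}+\big(\text{monomials, each divisible by some }X^{pe_k}\big).
\]
\end{lemma}
\begin{proof}
The two Tate modules are exact annihilators of each other. Counting orders, so are $V(x^{p^{k+1}})$ and $V(y^{p^{-k}})$ for every $k$. Hence a monomial $x^ay^b$ of $\mathbf e-1$ has $a,b>0$, and
\begin{equation}\label{integral}
a<p^{k+1}\ \Rightarrow\ b\in p^{-k}\ZZ,\qquad b<p^{1-k}\ \Rightarrow\ a\in p^k\ZZ.
\end{equation}
Modulo $(x^{p^{k+1}},y^{p^{1-k}})$, the series $\mathbf e$ is a perfect pairing of two groups of order $p$, with coordinates $x^{p^k}$ and $y^{p^{-k}}$. So $X^{e_k}$ occurs in $\mathbf e$. Its coefficient depends only on $k$ modulo $2$, because $\mathbf e(x^q,y^{1/q})=\mathbf e(x,y)$.

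Since $xy$ occurs, the identity $\mathbf e([a]x,y)=\mathbf e(x,[a]y)$ forces $[a]y=ay$. So the two exponents of each monomial are congruent modulo $q-1$. By its definition, $-P_j$ is the part of $\mathbf e$ whose exponents are congruent to $p^j$.

Let $x^ay^b$ be a monomial of $P_j$ that is divisible by no $X^{pe_k}$. Choose $k$ with $p^{k+1}\le a<p^{k+2}$. Then $b<p^{1-k}$. By \eqref{integral}, $a=p^ka'$ and $b=p^{-k-1}b'$ with integers $p\le a'<q$ and $0<b'<q$. The congruences force $a'=p$ and $b'=1$, so $(a,b)=e_{k+1}$.
\end{proof}

\begin{definition}\label{pair}
A \emph{Frobenius pair} consists of an $\FF[x^{1/p^\infty}]$-module $\Xi$ and an $\FF[y^{1/p^\infty}]$-module $\Psi$, on which $x$ and $y$ are locally nilpotent. They are equipped with an $\FF$-linear automorphism $\gamma$ of $\Xi$ and commuting $\FF$-linear automorphisms $\gamma,t$ of $\Psi$, such that
\[
\gamma x^a=x^{qa}\gamma,\qquad\gamma y^b=y^{b/q}\gamma,\qquad ty^b=y^{qb}t.
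\]
We let $\gamma$ act diagonally on $\Xi\otimes_\FF\Psi$ and set $\cT=(\Xi\otimes_\FF\Psi)/(\gamma-1)$. This is a smooth representation of $Q$, in which $Y_j$ acts by $P_j$ and $t$ acts by $1\otimes t$.
\end{definition}

\begin{proposition}\label{embedding}
There are a Frobenius pair and a $Q$-equivariant injection $\pi\hookrightarrow\cT$.
\end{proposition}
\begin{proof}
\textbf{Step 1: the Igusa ring.} Let $\cO_\partial$ be the $p$-adic completion of $A_{\GL_2(\OK)}[1/u]$, a product of two discrete valuation rings. Over $\cO_\partial$, the universal $p$-divisible group $\cG$ is an extension of an \'etale twist of $K/\OK$ by an \'etale twist of $\LT$. Let $\Spec\cI$ be the scheme of $\OK$-linear isomorphisms $\LT\times K/\OK\to\cG$. It is a $T_p\LT$-torsor over a pro-\'etale cover of $\Spec\cO_\partial$, so $\cI$ is flat and integral over $\cO_\partial$.

We claim that $L=\cI/p$ is perfect. Modulo $p$ we have $[p](X)=X^qg(X)$, where $g(0)$ is a uniformizer of $\FF_q\ps u$. The points of $\cG[p^n]$ that generate its \'etale quotient are cut out by $g([p^{n-1}](X))$, whose Weierstrass polynomial is Eisenstein. They therefore form the spectrum of a totally ramified extension of $\FF_q(\!(u)\!)$, of inseparable degree $q^n$. The union of these fields is perfect, and on each of the two components $L$ is ind-\'etale over this union. This proves the claim.

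It follows that the $p$-adic completion $\cR$ of $\cI\otimes_{\OK}\cO_{\Kbar}$ is $W(L)\widehat\otimes_{\OK}\cO_C$. This ring is perfectoid, with tilt $\cR^\flat=L\widehat\otimes_{\FF_q}\cO_{C^\flat}$.

\medskip\noindent\textbf{Step 2: the action of $B$.} Fix a generator $\varepsilon$ of $T_p\LT(\Kbar)$. It identifies $\Spec(\cI\otimes\Kbar)$ with the $B(\OK)$-torsor of those bases of $T_p\cG$ whose first vector lies in the connected part. We get a map $A\otimes\Kbar\to\cI\otimes\Kbar$.

Let $\fp\subset A$ be the radical ideal of the locus in the special fibre where the Drinfeld level structure vanishes on the first coordinate axis. It is stable under $B$, because quasi-isogenies respect connected parts. Let $A_\fp$ be the localization of $A$ at the generic points of this locus. For finite $K'/K$, the ring $\cI\otimes\cO_{K'}$ has reduced special fibre, so it is integrally closed in $\cI\otimes K'$. Thus $\cR$ is also the completed integral closure of $A_\fp\otimes\cO_{\Kbar}$ in $A_\fp\otimes\Kbar$. Hence $B$ acts $\cO_C$-linearly on $\cR$, compatibly with its action on $A$.

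Let $\Gal(\Kbar/K)$ act on $\cR=W(L)\widehat\otimes\cO_C$ through the second factor. On $A\otimes\Kbar$, this is the natural Galois action twisted by diagonal matrices through the Lubin--Tate character. So it commutes with $t$. Its ring of invariants is $W(L)$. Therefore $t$ acts on $\cR$ through an automorphism of $L$.

\medskip\noindent\textbf{Step 3: the operator $y$.} The group scheme $T_p\mathbb H=V(x)$ acts on $\Spec L$. By Cartier duality, its coaction is $\ell\mapsto\mathbf e(x,y)\ell$ modulo $x$, for a unique locally nilpotent operator $y^p$ on $L$. As $L$ is perfect, the coaction lifts uniquely to a ring homomorphism $\delta:L\to L\ps{x^{1/p^\infty}}$.

Identify $x$ with the coordinate of $\varepsilon$ in $\cO_{C^\flat}$. For $b\in\OK$, the element $n_b$ acts by translation by $b\varepsilon$. So on $\cR^\flat$ it sends $\ell\in L$ to $\delta(\ell)([b]x)$. The relation $tn_1t^{-1}=n_p$ becomes
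\begin{equation}\label{conj}
t\,\delta(t^{-1}\ell)(x)=\delta(\ell)(x^q).
\end{equation}
Modulo $x$, this gives $ty^pt^{-1}=y^{pq}$. We can then make $L$ an $\FF_q[y^{1/p^\infty}]$-module by setting $y^{p/q^n}=t^{-n}y^pt^n$. Iterating \eqref{conj} shows that, for every $n$,
\[
\delta(\ell)\equiv t^{-n}\mathbf e(x^{q^n},y)t^n\ell=\mathbf e(x,y)\ell\pmod{x^{q^n}}.
\]
Hence $\delta(\ell)=\mathbf e(x,y)\ell$, and $Y_j$ acts on $\cR^\flat$ by $P_j$.

Let $\gamma$ be the $q$-th power map. It commutes with $t$ and with $\delta$. Therefore $\mathbf e(x^q,\gamma y\gamma^{-1})=\mathbf e(x,y)=\mathbf e(x^q,y^{1/q})$. Since the pairing is perfect, $\gamma y^b\gamma^{-1}=y^{b/q}$. We obtain a Frobenius pair
\[
\Xi=(C^\flat/\cO_{C^\flat})\otimes_{\FF_q}\FF,\qquad\Psi=L\otimes_{\FF_q}\FF.
\]

\noindent\textbf{Step 4: cohomology.} The ring $\cI\otimes\cO_{\Kbar}$ is henselian along $p$. By \cite[Prop.~5.4.53]{GR03}, tilting and Artin--Schreier theory,
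\[
\mathbf H:=H^1(\Spec(\cI\otimes\Kbar),\FF)=H^1(\Spec\cR[1/p],\FF)=\big(\cR^\flat[1/x]/(\gamma-1)\big)\otimes_{\FF_q}\FF.
\]
We have $\cR^\flat[1/x]/\cR^\flat=L\otimes_{\FF_q}C^\flat/\cO_{C^\flat}$, so there is a $Q$-equivariant map $\mathbf H\to\cT$. The operator $\gamma-1$ is bijective on topologically nilpotent elements. So the kernel of this map is a quotient of $L\otimes\overline\FF_p\otimes\FF$, on which $N$ acts trivially.

Proposition \ref{classes} gives a $B$-equivariant map $\pi\to\mathbf H$. By Lemma \ref{cycle}(iv), it remains only to show that this map is nonzero.

\medskip\noindent\textbf{Step 5: non-vanishing.} Let $\Sigma\subseteq B(\OK)$ be the stabilizer of a connected component of $\Spec(\cI\otimes\Kbar)$. It contains $N_0$, which acts trivially on $L\otimes\overline\FF_p$. It surjects onto $\OK^\times$ through its action on the \'etale quotient, by the total ramification in Step 1. It lies in $\SL_2(K)$ by (L2). So $\Sigma=B\cap\SL_2(\OK)$.

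The ring $(\cI\otimes\Kbar)^{B\cap I_1}$ is a product of fields. These are the boundary fields of the annuli in $M_{I_1}/p^\ZZ$, completed at the Gauss norm and extended to $\Kbar$, at the ends where the subgroup of order $q$ is connected. The kernel of the map from the $H^1$ of this ring to $\mathbf H$ is a sum of copies of $\Hom(\Sigma\cap I_1,\FF)$. On this space $T_q^1$ acts through characters among $1$, $a^{\pm2}$ and $a^{\pm2p}$.

Suppose that $v_0$ and $\Pi v_0$ both map to zero in $\mathbf H$. By \eqref{character} and (L3), the class of level $I_1$ in Proposition \ref{classes} then vanishes over the boundary fields at both ends of every annulus. A unit that is a $p$-th power in a boundary field is a $p$-th power near that end, as one sees by approximating its root by a rational function. A torsor on an annulus that is trivial near both ends extends to $\PP^1_C$, and is therefore trivial. This contradicts Proposition \ref{classes}.
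\end{proof}

\section{Solving the relations in \texorpdfstring{$\cT$}{T}}\label{Sec comp}

In this section we fix an injection $\pi\hookrightarrow\cT$ as in Proposition \ref{embedding} and determine the image of $v_0$. The main result is Theorem \ref{model}. We first construct a filtration of $\cT$.

Let $\mathcal C_k$ be the closed cone spanned by $e_k$ and $e_{k+1}$. For $\xi\in\RR^2$, put $\ang\xi_k=\xi_ke_k+\xi_{k+1}e_{k+1}$. Let $l_k$ be the linear form with $l_k(\ang\xi_k)=|\xi|$. On the closed positive quadrant, define $\deg=\inf_kl_k$.

This function equals $l_k$ on $\mathcal C_k$ and vanishes on the axes. It is superadditive. On the open quadrant it is strictly increasing, and there $\deg(z+z')=\deg z+\deg z'$ holds if and only if $z$ and $z'$ lie in a common cone $\mathcal C_k$.

Let $t$ and $\gamma$ act on $\RR^2$ by $t(a,b)=(a,qb)$ and $\gamma(a,b)=(qa,b/q)$. Then
\[
t\ang\xi_k=\ang{\varphi\xi}_{k-1},\qquad\gamma\ang\xi_k=\ang\xi_{k+2}.
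\]

Let $\Xi_a\subseteq\Xi$ be the subspace killed by every $x^{a'}$ with $a'>a$, so that $\Xi_a=0$ for $a<0$. Put $\gr_a\Xi=\Xi_a/\bigcup_{a'<a}\Xi_{a'}$. Define $\Psi_b$ and $\gr_b\Psi$ in the same way. For $z=(a,b)$, put
\[
F_z=\Xi_a\otimes\Psi_b,\qquad G_z=\gr_a\Xi\otimes\gr_b\Psi.
\]
For $z>0$, multiplication by a monomial $X^{z'}$ is an \emph{injective} map $G_{z+z'}\to G_z$.

Let $\cT_d$ be the image of $\sum_{\deg z\le d}F_z$ in $\cT$, and let $\cT_{<d}=\bigcup_{d'<d}\cT_{d'}$. For $h\in\cT$, put $\deg h=\inf\{d\ge0:h\in\cT_d\}$. We have
\[
t\cT_d=\cT_{pd},\qquad Y_j\cT_d\subseteq\cT_{d-1},\qquad\cT_d=0\ \text{ for }d<0.
\]
We write $c^m=c_0^{m_0}c_1^{m_1}$, with $c_j$ as in Lemma \ref{series}.

\begin{lemma}\label{symbols}
Let $d>0$.
\begin{enumerate}
\item We have $\cT_d/\cT_{<d}=\big(\bigoplus_{\deg z=d}G_z\big)/(\gamma-1)$. If $\deg h=d$, then $h\in\cT_d$.
\end{enumerate}
Summing over $\gamma$-translates, we attach to $h\in\cT_d$ its \emph{symbols} $h(z)\in G_z$, for $\deg z=d$. They satisfy $h(\gamma z)=\gamma h(z)$ and have finite support modulo $\gamma$.
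\begin{enumerate}\setcounter{enumi}{1}
\item If $\deg z=d-1>0$, then $(Y_jh)(z)=c_j\sum_kX^{e_k}h(z+e_k)$. The sum is over those $k\equiv j$ for which $z$ and $e_k$ lie in a common cone. It has the two terms $k=l\pm1$ if $z\in\RR e_l$ with $l\not\equiv j$, and one term otherwise.
\item If $Y^mh=0$ whenever $|m|\ge d$, then $\deg h\le d+2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose bases adapted to the filtrations in finite-dimensional subspaces of $\Xi$ and $\Psi$. This shows that the graded piece of $\Xi\otimes\Psi$ in degree $d$ is $\bigoplus_{\deg z=d}G_z$. The operator $\gamma-1$ is injective on it, because $\gamma^\ZZ$ acts freely on the indices. The first assertion of (i) follows.

Represent $h$ in $\Xi'\otimes\Psi'$, where $\Xi'$ and $\Psi'$ are finitely generated $\FF[\gamma^{\pm1}]$-submodules. Elements whose positive filtration levels lie in distinct $q^\ZZ$-orbits are independent over $\FF[\gamma^{\pm1}]$. So the positive jumps in $\Xi'$ and $\Psi'$ form finitely many orbits, and the positive degrees in $\Xi'\otimes\Psi'$ accumulate only at $0$ and $\infty$. When a representative has zero symbols, we can lower its degree inside $\Xi'\otimes\Psi'$. If $\deg h>0$, this process stops, which completes the proof of (i).

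Part (ii) follows from Lemma \ref{series} and the equality case of superadditivity.

For (iii), let $h(\ang\xi_k)$ be a nonzero symbol in degree $\deg h$, with $\xi\ge0$. Put $m_j=\max(\lceil\xi_j\rceil-1,0)$. When (ii) is used to compute $(Y^mh)(\ang{\xi-m}_k)$, each step has a single term. So this symbol is $c^mX^{\ang m_k}h(\ang\xi_k)\ne0$. Hence $\deg h-2\le|m|<d$.
\end{proof}

For a class $\zeta\in(\RR/\ZZ[1/p])^2$, let $\mathbb E_\zeta=\varprojlim_{0<z\in\zeta}G_z$. This space embeds in each of the $G_z$. The operators $t$ and $\gamma$ act on $\mathbb E=\bigoplus_\zeta\mathbb E_\zeta$. Put $\Phi=t^4\gamma^2$, which acts on $\RR^2$ as multiplication by $q^2$.

\begin{lemma}\label{lifts}
Let $w\in\mathbb E_\zeta$ satisfy $\Phi w=\mu w$ with $\mu\in\FF^\times$.
\begin{enumerate}
\item There is a unique family of elements $[w]_z\in F_z$, for $z\in\zeta$, that lifts $w$ for $z>0$ and satisfies $X^{z'}[w]_z=[w]_{z-z'}$ and $\Phi[w]_z=\mu[w]_{q^2z}$. Moreover $t[w]_z=[tw]_{tz}$ and $\gamma[w]_z=[\gamma w]_{\gamma z}$.
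\item If $\ang\xi_k\in\zeta$ and $|\xi|-|m|<p-2$, then $Y^m[w]_{\ang\xi_k}=c^m[w]_{\ang{\xi-m}_k}$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that $w\neq0$. Choose $z_0>0$ in $\zeta$ and a lift $\tilde w\in F_{z_0}$ of $w$. For large $n$, put
\[
[w]_z=\mu^{-n}X^{q^{2n}z_0-z}\Phi^n\tilde w.
\]
Two lifts differ by an element of $F_{z_0-(\epsilon,0)}+F_{z_0-(0,\epsilon)}$ for some $\epsilon>0$. The displayed operator kills such an element when $n$ is large. So $[w]_z$ is independent of $\tilde w$. It is independent of $n$ because $\mu^{-1}X^{(q^2-1)z_0}\Phi\tilde w$ is another lift. This gives existence and uniqueness, and uniqueness gives the last assertion of (i).

By Lemma \ref{series}, the form $l_k$ is at least $p-1$ on every exponent occurring in $P_0$ or $P_1$, except $e_k$ and $e_{k+1}$. So in $Y^m[w]_{\ang\xi_k}$, every term other than the one in (ii) is a multiple of some $[w]_z$ with $l_k(z)\le|\xi|-|m|-(p-2)<0$. Such a $z$ has a negative coordinate, so $[w]_z=0$.
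\end{proof}

We now use the relations of \S\ref{Sec weights}. Put $\theta_i=\sum_{n\ge0}a_{i+n}p^{-n-1}\in(0,1)$. Then
\begin{equation}\label{theta}
p\theta_i=a_i+\theta_{i+1},\qquad\theta_{i+2}=1-\theta_i.
\end{equation}
Define $\xi^{(i)}$ by $\xi^{(i)}_i=\theta_i$ and $\xi^{(i)}_{i+1}=1$, so that $\xi^{(i+1)}=\varphi\xi^{(i)}-m^{(i)}$. For $\eta\in\xi^{(i)}+\ZZ^2$ and large $n$, put
\[
v_{i,\eta}=Y^{\varphi^n\xi^{(i-n)}-\eta}\,t^nv_{i-n}.
\]
By Lemma \ref{cycle}(i), this does not depend on $n$. We have
\[
v_{i,\xi^{(i)}}=v_i,\qquad Y^mv_{i,\eta}=v_{i,\eta-m},\qquad tv_{i,\eta}=v_{i+1,\varphi\eta}.
\]
Such systems of divided vectors also underlie the computation of $D_A(\pi)$ in \cite{BHHMS3}.

\begin{lemma}\label{bound}
We have $v_{i,\eta}=0$ if $|\eta|\le0$, and $v_{i,\eta}\in\cT_{|\eta|}$ in general.
\end{lemma}
\begin{proof}
Write $\alpha=\eta_{i+1}\in\ZZ$ and $\beta=\eta_i$. We use the relations
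\[
Y_{i+1}v_i=0,\qquad Y_i^{a_{i-1}+2}tv_{i-1}=0,\qquad Y_{i+1}\Pi v_{i-1}=0,
\]
together with Lemma \ref{cycle}(ii) and the inequality $a_{i-2}\ge2$. They show that $v_{i,\eta}=0$ in each of the following cases, for $n=0$:
\[
\begin{array}{ll}
\alpha\le0,&\beta\le p^n\theta_{i-n};\\
\alpha\le p^{n+1},&\beta\le p^n(\theta_{i-n}-2);\\
\alpha\le2p^n,&\beta\le p^n(\theta_{i-n}-1).
\end{array}
\]
Applying $t^n$ gives the same vanishing for every $n\ge0$.

Suppose that $\alpha+\beta\le0$. If $\alpha\le0$, the first case applies with $n$ large. Otherwise choose $n$ with $p^n\le\alpha\le p^{n+1}$. The second case applies if $\alpha\ge2p^n$, and the third applies if $\alpha\le2p^n$. This proves the first assertion.

For $|\eta|>0$, Lemma \ref{symbols}(iii) now gives $\deg v_{i,\eta}\le|\eta|+2$. We apply this bound to $t^nv_{i,\eta}$, divide by $p^n$ and let $n$ tend to infinity. This gives $\deg v_{i,\eta}\le|\eta|$.
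\end{proof}

Put $z_\pm=\theta_0e_0+e_{\pm1}$. Both points lie in the class $\zeta_0$ of $(\theta_0,\theta_0)$.

\begin{proposition}\label{solution}
There is $\nu\in\FF^\times$, depending only on $\sigma_0$, with the following property. There is a nonzero $w\in\mathbb E_{\zeta_0}$ such that
\[
t^2w=\nu w,\qquad\gamma^2w=w,\qquad v_0=[w]_{z_+}-[w]_{z_-}\ \text{ in }\cT.
\]
\end{proposition}
\begin{proof}
We take the symbols of $v_{i,\eta}$ in degree $|\eta|$.

\medskip\noindent\textbf{Step 1: the support of the symbols.} Let $S_{i,k}$ be the set of $\delta\in\RR^2$ with $|\delta|=0$ such that $v_{i,\eta}(\ang{\eta+\delta}_k)\ne0$ for some $\eta$ with $\eta+\delta>0$. By Lemma \ref{symbols}(ii) and the injectivity of the monomials, the condition then holds for every such $\eta$. So $S_{i,k}$ meets each bounded set in a finite set.

We have $\varphi S_{i,k}=S_{i+1,k-1}$ and $S_{i+4,k}=S_{i,k}=S_{i,k+2}$. Thus $S_{i,k}$ is stable under multiplication by $p^{-4}$, which forces $S_{i,k}\subseteq\{0\}$.

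Consequently $\ang{\xi^{(i)}}_k$ is the only point in the interior of $\mathcal C_k$ at which $v_i$ can have a nonzero symbol. There is no nonzero symbol at a point $z\in\RR e_l$ either. To see this, write $v_i=Y_{l+1}v_{i,\eta}$ and apply Lemma \ref{symbols}(ii). In the points $z+e_{l\pm1}$, the coefficient of $e_{l\pm1}$ is $1$, whereas $\eta_{l+1}>1$.

\medskip\noindent\textbf{Step 2: the symbols determine the $v_i$.} The elements $c^{\eta-\xi^{(i)}}v_{i,\eta}(\ang\eta_k)$, for $\eta>0$, define an element $w_{i,k}\in\mathbb E$. We have
\[
w_{i,k+2}=\gamma w_{i,k},\qquad w_{i+1,k-1}=c^{m^{(i)}}tw_{i,k},\qquad w_{i+4,k}=\lambda w_{i,k}.
\]
So the $w_{i,k}$ are eigenvectors of $\Phi$, and we may define
\[
v_i'=\sum_{k\in\{-1,0\}}[w_{i,k}]_{\ang{\xi^{(i)}}_k}\in\cT.
\]
Lemma \ref{lifts} gives $v_{i+1}'=Y^{m^{(i)}}tv_i'$ and $v'_{i+4}=\lambda v_i'$.

By Step 1, there is $\epsilon>0$ such that $v_i-v_i'\in\cT_{|\xi^{(i)}|-\epsilon}$ for all $i$. Applying the recursion $n$ times gives $v_{i+n}-v_{i+n}'\in\cT_{|\xi^{(i+n)}|-p^n\epsilon}$, and this space is zero for large $n$. By periodicity, $v_i=v_i'$ for all $i$.

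The symbol of $Y_1v_0=0$ at $\theta_0e_0$ is $c_1(w_{0,0}+w_{0,-1})$. So, with $w=w_{0,0}$, we have $v_0=[w]_{z_+}-[w]_{z_-}$. In particular $w\ne0$.

\medskip\noindent\textbf{Step 3: the Weyl element.} By Lemma \ref{cycle}(ii),
\begin{equation}\label{weyl}
v_0=\epsilon_0\epsilon_0'\,Y^r\,t\,Y^{(p-1,p-1)-r}\,t\,v_0.
\end{equation}
We compute the right side with Lemma \ref{lifts}. The successive indices are
\begin{align*}
z_\pm&\ \longmapsto\ pe_{-1\pm1}+p\theta_0e_{-1}\\
&\ \longmapsto\ (r_0+1)e_{-1\pm1}-\theta_3e_{-1}\\
&\ \longmapsto\ p(r_0+1)e_{-2\pm1}-p\theta_3e_{-2}=(r_1+1)e_{-2\pm1}+(r_0+\theta_0)e_{-2\pm2}\\
&\ \longmapsto\ e_{-2\pm1}+\theta_0e_{-2\pm2}.
\end{align*}
The equality uses $e_{k-1}+e_{k+1}=(p+p^{-1})e_k$, and also
\[
p\theta_3=r_0+\theta_0,\qquad(q+1)\theta_3=p(r_0+1)-(r_1+1),
\]
which follow from \eqref{theta}. Lemma \ref{lifts}(ii) applies to the second and fourth arrows, because $r_0+1-\theta_3<p-2$ and $1+\theta_0<p-2$.

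The final index is $z_-$ for the upper sign and $\gamma^{-2}z_+$ for the lower sign. Put $\nu^{-1}=-\epsilon_0\epsilon_0'(c_0c_1)^{p-1}$. Then \eqref{weyl} becomes
\[
[w]_{z_+}-[w]_{z_-}=\nu^{-1}\big([\gamma^2t^2w]_{z_+}-[t^2w]_{z_-}\big)\quad\text{in }\cT.
\]
The points $z_+$ and $z_-$ lie in different $\gamma$-orbits. Comparing symbols gives $t^2w=\nu w=\gamma^2t^2w$.
\end{proof}

Let $E_\nu=\FF[t,\gamma]/(t^2-\nu,\gamma^2-1)$. We grade it by placing $t^i\gamma^j$ in the class $t^i\gamma^j\zeta_0$. For a graded quotient $E$ of $E_\nu$, put
\[
\cT(E)=\Big(\bigoplus_{z>0}E_{\bar z}\Big)\Big/(\gamma-1),
\]
where $\bar z$ is the class of $z$. We write $[w]_z$ for an element of the summand indexed by $z$, and we let monomials, $t$ and $\gamma$ act by the formulas of Lemma \ref{lifts}(i). Letting $Y_j$ act by $P_j$ makes $\cT(E)$ a smooth representation of $Q$. Let $\mathfrak a(E)\subseteq\FF[Q]$ be the annihilator of the vector $[1]_{z_+}-[1]_{z_-}$.

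\begin{theorem}\label{model}
The annihilator $\mathfrak a$ of $v_0$ in $\FF[Q]$ is $\mathfrak a(E_\nu)$. In particular it depends only on $\sigma_0$.
\end{theorem}
\begin{proof}
Let $E\subseteq\mathbb E$ be the span of the vectors $t^i\gamma^jw$. It is a nonzero graded quotient of $E_\nu$. Lemma \ref{lifts} gives a $Q$-equivariant map $\cT(E)\to\cT$, which is injective because it is injective on symbols. So $\mathfrak a=\mathfrak a(E)$ by Proposition \ref{solution}.

By \eqref{theta}, $q\theta_0\equiv-\theta_0$ modulo $\ZZ[1/p]$. The degrees of $1,t,\gamma,t\gamma$ are therefore the classes of $(\pm\theta_0,\pm\theta_0)$. The denominator of $\theta_0$ is prime to $p$, so these four classes are distinct unless $\theta_0=1/2$. When they are distinct, $E=E_\nu$.

Suppose that $\theta_0=1/2$. We may enlarge $\FF$ so that it contains $\sqrt\nu$ and an element $\beta$ with $\beta^{q-1}=-1$. Then $E_\nu$ is the sum of four lines, on which $(t,\gamma)$ acts by $(\pm\sqrt\nu,\pm1)$, and $E$ is the sum of some of them.

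Consider the maps that multiply $[1]_{(a,b)}$ by $\beta^{2a}$ and by $\beta^{2b}$ respectively. The first changes the sign of $\gamma$, and the second changes the signs of both $t$ and $\gamma$. Each preserves the line spanned by $[1]_{z_+}-[1]_{z_-}$. By Lemma \ref{series}, each rescales $Y_j$ by $\beta^{-2p^j}$, as does conjugation by an element of $T_q$. So the four ideals attached to the four lines are conjugate under $T_q$.

The ideal $\mathfrak a$ is stable under $T_q$, because $v_0$ is an eigenvector. It is the intersection of some of the four ideals, so it is the intersection of all four. This intersection is $\mathfrak a(E_\nu)$.
\end{proof}

\section{The main theorem}\label{Sec main}

In this section we pass from $Q$ to $G$, by an argument from \cite{Pas07}, and finish the proofs.

\begin{proof}[Proof of Theorem \ref{main}]
Let $\pi$ and $\pi'$ satisfy (a)--(c). They are absolutely irreducible, so we may enlarge $\FF$. After an unramified twist, we may assume that $p$ acts trivially on both. Let $v_0\in\pi$ and $v_0'\in\pi'$ be as in Lemma \ref{cycle}.

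By Lemma \ref{cycle}(ii), $\FF[Q]v_0$ contains $\sigma_0$. The Iwasawa decomposition $G=Q\cdot\GL_2(\OK)\cdot p^\ZZ$ then gives $\pi=\FF[Q]v_0$. Likewise $\pi'=\FF[Q]v_0'$. By Theorem \ref{model}, there is a $Q$-equivariant isomorphism $\phi:\pi\to\pi'$ with $\phi(v_0)=v_0'$.

The constant $\epsilon_0$ is the same for $\pi$ and $\pi'$, so $\phi(t\Pi v_0)=t\Pi v_0'$. Hence, on $\sigma_0=\FF[N_0]t\Pi v_0$, the map $\phi$ agrees with the $\GL_2(\OK)$-equivariant embedding $\sigma_0\to\pi'$ that sends $v_0$ to $v_0'$.

By the Iwasawa decomposition again, $\phi(gv)=g\phi(v)$ for all $g\in G$ and $v\in\sigma_0$. Since $\sigma_0$ generates $\pi$, the map $\phi$ is $G$-equivariant.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{local} and \ref{others}]
Corollary \ref{local} holds because $\pi(\rbar)$ satisfies (a)--(c), and these conditions involve only $\rhobar$. The first assertion of Corollary \ref{others} restates the theorem. For the rest, the Gelfand--Kirillov dimension is at most $[K:\QQ_p]=2$ for objects of $\mathcal C$ by \cite{BHHMS2}. By \cite{Sor26}, the same bound holds for admissible Banach representations whose locally analytic vectors have an infinitesimal character, and hence for the subquotients of their reductions.
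\end{proof}

\end{document}
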